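\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,booktabs}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\def\GL{\operatorname{GL}}
\def\U{\operatorname{U}}
\def\Sp{\operatorname{Sp}}
\def\SO{\operatorname{SO}}
\def\SL{\operatorname{SL}}
\def\Or{\operatorname{O}}
\def\Hom{\operatorname{Hom}}
\def\Ind{\operatorname{Ind}}
\def\ind{\operatorname{ind}}
\def\St{\operatorname{St}}
\def\I{\operatorname{I}}
\def\R{\operatorname{R}}
\def\Ql{\overline{\mathbb{Q}}_{\ell}}
\def\Fl{\overline{\mathbb{F}}_{\ell}}
\def\cE{\mathcal{E}}
\def\wt{\widetilde}
\begin{document}

\title{Supercuspidal support of $\ell$-modular representations of $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

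\begin{abstract}
\noindent Let $G$ be a unitary, symplectic or special orthogonal group over a non-archimedean local field of odd residual characteristic $p$, and let $\ell\neq p$ be a prime. We determine exactly when the supercuspidal support of every irreducible $\ell$-modular representation of $G$ is unique up to conjugacy in the full isometry group.
\end{abstract}

\section{Introduction}

Let $G$ be a reductive $p$-adic group and $\ell\neq p$ a prime. An irreducible smooth $\Fl$-representation of $G$ is \emph{supercuspidal} if it is not a subquotient of any representation parabolically induced from an irreducible representation of a proper Levi subgroup. Every irreducible $\pi$ is a subquotient of some $i_P^G(\sigma)$ with $\sigma$ a supercuspidal representation of a Levi factor $M$ of $P$. The set of all such pairs $(M,\sigma)$ is the \emph{supercuspidal support} of $\pi$. In characteristic zero this set is one conjugacy class, and the Bernstein decomposition rests on that fact.

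In characteristic $\ell$, unicity was proved for $\GL_n$ and its inner forms by Vign\'eras \cite{Vig96,Vig98} and M\'inguez--S\'echerre \cite{MiSe}, for $\SL_n$ by Cui \cite{Cui}, and for the unramified group $\U(2,1)$ with $p$ odd by Kurinczuk \cite{Kur}, who proposed extending it to classical groups. It also holds when $\ell$ is banal, see Dat--Helm--Kurinczuk--Moss \cite{DHKM}. However, Dudas \cite{Dud} found a counterexample for $\Sp_8(\mathbb F_q)$ with $\ell\mid q^2+1$, and Dat \cite{Dat18} lifted it to the $p$-adic group $\Sp_8$. The problem is therefore to decide for which classical groups and which $\ell$ unicity holds. We solve it for $p$ odd.

Let $G$ be a unitary, symplectic or special orthogonal group of Witt index $r$ over a local field $F_0$ whose residue field has odd cardinality $q$. Let $G^+$ be the full isometry group. We say that $G$ \emph{has unicity} if the supercuspidal support of each irreducible $\Fl$-representation lies in one $G^+$-conjugacy class. This is the same as $G$-conjugacy unless $G$ is an even special orthogonal group. If $q$ has even order modulo $\ell$ we write this order as $2d$. We then call $(G,\ell)$ \emph{exceptional} in the following cases.
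\begin{enumerate}[(E1)]
\item $d=1$, $G$ is quasi-split and not an unramified unitary group, and either $r=2$, or $r=3$ and $G$ is special orthogonal.
\item $d=2$, and $G$ is a special orthogonal group in $8$ or $10$ variables which splits over an unramified extension.
\item $d=3$, and $G$ is an unramified unitary group in $6$ variables.
\end{enumerate}

\begin{theorem}[Theorem \ref{main}]
Unicity fails for $G$ if and only if $q$ has even order $2d$ modulo $\ell$, the pair $(G,\ell)$ is not exceptional, and one of the following holds:
\begin{enumerate}
\item $G$ is an unramified unitary group, $d$ is odd, and $3\leqslant d\leqslant r$;
\item $G$ is not an unramified unitary group, and $2d\leqslant r$.
\end{enumerate}
\end{theorem}

Thus every classical group has unicity when $\ell=2$ or $\ell\mid q-1$, and every unramified unitary group has unicity when $\ell\mid q+1$. Kurinczuk's theorem extends, for all $\ell$, to unramified unitary groups in at most six variables, and fails in seven variables when $3\neq\ell\mid q^2-q+1$. For odd $\ell\mid q+1$ unicity already fails for $\Sp_6$, and for some groups of Witt index two.

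We first study finite classical groups. A criterion of Hiss \cite{Hiss} and the vanishing of projective characters on $\ell$-singular elements restrict the possible supercuspidal representations. We combine this with the Brauer trees of Fong--Srinivasan \cite{FS90} and, as in Cui's work, with Gelfand--Graev representations. Our counterexamples come from the positivity of the decomposition numbers of Lusztig-induced characters. This is a standard tool, used for instance in the tables of Dudas--Malle \cite{DuMa}, but we do not need any decomposition matrix. For $d\geqslant2$ the counterexamples generalise that of Dudas. For $d=1$ they are of another kind: the two supports have the same Levi subgroup.

We then pass to $G$ by $\kappa$-induction, using the types of Stevens \cite{St08}, Miyauchi--Stevens \cite{MiSt} and Kurinczuk--Stevens \cite{KS}. Here we follow Kurinczuk's idea of lifting the inducing representation to characteristic zero and applying covers, and Dat's method for lifting counterexamples. Helm--Kurinczuk--Skodlerack--Stevens \cite[\S1.2]{HKSS} suggest such a passage by way of endo-parameters, which we do not need. Types determine the part of the support which lives on the classical factor of the Levi subgroup. The parameters of Fargues--Scholze \cite{FaSc} then determine the rest.

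\begin{theorem}[Theorem \ref{FSthm}]
Two pairs in the supercuspidal support of an irreducible representation of $G$ are $G^+$-conjugate as soon as their classical parts are equivalent.
\end{theorem}

We do not treat $p=2$. For even special orthogonal groups, we do not decide whether $G^+$-conjugacy can be refined to $G$-conjugacy.

\section{Notation}

\subsection{Classical groups}
Let $F_0$ be a non-archimedean local field, of any characteristic, with residue field of odd cardinality $q$ and characteristic $p$. Let $F/F_0$ have degree at most two and let $V$ be a non-degenerate $\varepsilon$-hermitian space over $F$ of Witt index $r$. Let $G^+$ be its isometry group and $G=G(V)$ the group of points of the identity component. We exclude the torus $\SO(1,1)$. The residue field of a local field $E$ is $k_E$.

A Levi subgroup of $G$ has the form $M=\GL_{n_1}(F)\times\cdots\times\GL_{n_k}(F)\times G(V_0)$, where $V_0$ is the space fixed by the split centre of $M$. An irreducible representation of $M$ has the form $\sigma=\sigma_1\otimes\cdots\otimes\sigma_k\otimes\sigma_0$. We call $(V_0,\sigma_0)$ the \emph{classical part} of $(M,\sigma)$. Two classical parts are \emph{equivalent} if an isometry carries one to the other.

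Representations are smooth, and are called $\ell$-adic or $\ell$-modular according as their coefficients are $\Ql$ or $\Fl$. We write $r_\ell$ for semisimplified reduction modulo $\ell$. Parabolic induction is normalised by compatible square roots of $q$.

\subsection{Finite classical groups}
Let $Q$ be a power of $p$. A \emph{finite classical group over $\mathbb F_Q$} is one of $\U_n(Q)\subset\GL_n(Q^2)$, $\Sp_n(Q)$, $\Or_n(Q)$ and $\SO_n(Q)$. For $n$ even, the superscripts $+$ and $-$ denote the split and non-split orthogonal forms. We also meet the determinant one subgroup $\mathrm S(\Or_a\times\Or_b)$, and direct products of all these groups. For such a group $H$, let $H^+$ be the product of the full isometry groups and $H^\circ$ the group of points of the identity component.

Parabolic subgroups of $H$ are the stabilisers of flags of totally isotropic subspaces. Levi subgroups and classical parts are defined as above, and $i_L^H$ and $r_L^H$ denote Harish-Chandra induction and restriction. Cuspidality and supercuspidality are tested on all non-trivial flags, so a split orthogonal plane carries no cuspidal representation. In the absence of such a plane, an irreducible representation of $H$ is (super)cuspidal if and only if its constituents on $H^\circ$ are. A \emph{simple module} is an irreducible $\ell$-modular representation, and $\Phi_S$ is the ordinary character of the projective cover of a simple module $S$.

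\section{Supercuspidal representations of finite classical groups}

In this section and the next, $H$ is a finite classical group over $\mathbb F_Q$ and $K=H^\circ$. In this section we also allow general linear groups.

\subsection{Lusztig series}
We use the following facts; see Geck--Malle \cite{GM} for the ordinary character theory. For a semisimple element $s$ of the dual group $K^*$, let $\cE(K,s)$ be its rational Lusztig series and $C(s)$ its connected centraliser. The group $C(s)$ is a product of general linear, unitary, symplectic and special orthogonal groups, which we call its \emph{factors}.

\begin{enumerate}[(F1)]
\item (Brou\'e--Michel \cite{BrMi}.) Each simple module $S$ of $K$ lies in the \emph{series} of a semisimple $\ell'$-element $s$: the constituents of $\Phi_S$ lie in the sets $\cE(K,st)$, with $t$ an $\ell$-element commuting with $s$. The Deligne--Lusztig characters $R_T^K(st)$ and $R_T^K(s)$ agree on $\ell$-regular elements, so
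\begin{equation}\label{shift}
\langle\Phi_S,R_T^K(st)\rangle=\langle\Phi_S,R_T^K(s)\rangle .
\end{equation}
\item (Lusztig.) If $\cE(K,s)$ contains a cuspidal character then $C(s)$ has a cuspidal unipotent character $\lambda$, which is unique. All cuspidal members of $\cE(K,s)$ have the same multiplicity $\pm\langle\lambda,R_T^{C(s)}(1)\rangle$ in $R^K_T(s)$. A factor of absolute rank $m$ with a cuspidal unipotent character has $m=1$ if it is general linear, $m=a(a+1)/2$ if it is unitary, $m=a(a+1)$ in types $B$ and $C$, and $m=a^2$ in type $D$, for some integer $a$.
\item (Asai, Fong--Srinivasan \cite{FS89}, Brou\'e--Malle--Michel \cite[Theorem 3.2]{BMM}.) Let $d\geqslant1$, with $d$ odd if $K$ is unitary. By a \emph{hook} we mean a $d$-hook of a partition if $K$ is unitary, and a $d$-cohook of a symbol otherwise. Lusztig induction from $\U_1(Q^d)\times K_1$ sends a unipotent character of $K_1$ to a sum, with signs, of the characters obtained by adding a hook. If $\lambda$ has no hook, then the constituents of its Lusztig induction from $\U_1(Q^d)^j\times K_0$ are exactly the unipotent characters of $K$ with core $\lambda$.
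\end{enumerate}

An \emph{$\ell'$-character} of $H$ is an irreducible character lying above some $\cE(K,s)$ with $s$ an $\ell'$-element. Let $\Phi'_S$ be the part of $\Phi_S$ made of $\ell'$-characters. It is non-zero by \eqref{shift}, because the regular character is uniform. We call $S$ \emph{thin} if $\Phi'_S$ is irreducible. We say that $S$ \emph{lifts uniquely} if in addition $r_\ell(\Phi'_S)=S$.

\begin{enumerate}[(F1)]\setcounter{enumi}{3}
\item (Geck--Hiss \cite{GH}, Geck \cite{Geck}.) If $\ell$ is odd, the $\Phi'_S$ with $S$ in the series $s$ form a basis of $\mathbb Z\cE(K,s)$. Let $(\varphi_S)$ be the dual basis. Then $\varphi_S$ agrees with the Brauer character of $S$ on $\ell$-regular elements. By the same result for Levi subgroups, $S$ is cuspidal if and only if all proper Harish-Chandra restrictions of $\varphi_S$ vanish.
\end{enumerate}

If $K$ is symplectic or even special orthogonal, let $\wt K$ be the connected group of similitudes; otherwise let $\wt K=K$. Then $\wt K$ has connected centre and satisfies the facts above. We often assume:
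\begin{equation}\tag{$*$}
\ell\text{ is odd and }Q\text{ has even order modulo }\ell.
\end{equation}

\begin{lemma}[Hiss \cite{Hiss}]\label{hiss}
A simple module $\tau$ is supercuspidal if and only if every constituent of $\Phi_\tau$ is cuspidal. If $(L,\tau)$ is in the supercuspidal support of $S$, then $\Phi_\tau$ is a summand of $r_L^H(\Phi_S)$.
\end{lemma}

\begin{proof}
The character $r_L^H(\Phi_S)$ is projective. By adjunction, the multiplicity of $\Phi_\tau$ in it is the multiplicity of $S$ in $i_L^H(\tau)$. Both statements follow.
\end{proof}

\begin{lemma}\label{clifford}~
\begin{enumerate}
\item Assume $(*)$. If a simple module of $\wt K$ is thin, or lifts uniquely, then the same is true of its constituents on $K$. A simple module of $H$ above a thin module of $K$ is thin.
\item Let $\ell$ be arbitrary, let $[L:L^\circ]\leqslant2$, and let $\tau$ be a simple module of $L$ whose constituents on $L^\circ$ lift uniquely. Then every constituent of $\Phi'_\tau$ reduces to $\tau$.
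\end{enumerate}
\end{lemma}

\begin{proof}
(1) The scalars in $\wt K\neq K$ form a central $\ell'$-group, and together with $K$ they generate a subgroup of index two. So in both cases we have groups $A\subset B$ of index two, with sign character $\epsilon$, and a simple $B$-module $S$ above a simple $A$-module $S_0$. Either $S|_A=S_0$ and $\Phi'_S|_A=\Phi'_{S_0}$, or $S=\Ind S_0$ and $\Phi'_S=\Ind\Phi'_{S_0}$.

In the first situation, $S$ is thin if $S_0$ is. Conversely $S\not\simeq S\otimes\epsilon$, so $\Phi'_S\neq\epsilon\Phi'_S$ if $B$ satisfies (F4), and then $S_0$ is thin if $S$ is. In the second situation, $S_0$ is thin if $S$ is. Conversely $S_0$ is not $B$-stable, so $\Phi'_{S_0}$ is not $B$-stable if $A$ satisfies (F4), and then $S$ is thin if $S_0$ is. The statement on lifting follows by comparing degrees.

(2) A constituent $\wt\tau$ of $\Phi'_\tau$ lies above $\Phi'_{\tau^\circ}$ for a constituent $\tau^\circ$ of $\tau|_{L^\circ}$. Now $\tau^\circ$ and $\Phi'_{\tau^\circ}$ determine each other, so they have the same stabiliser in $L$. Hence $\wt\tau$ and $\tau$ have the same degree.
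\end{proof}

\subsection{Restrictions on supercuspidals}

\begin{lemma}\label{factors}
Let $\tau$ be a supercuspidal module of $K$ in the series $s$, and let $C_1$ be a factor of $C(s)$, over the field $\mathbb F_{Q_1}$.
\begin{enumerate}
\item If $C_1$ is general linear, or if $\ell\mid Q_1+1$, then $C_1$ is a torus.
\item $C_1$ is not $\U_6(Q_1)$ with $Q_1$ of order $6$ modulo $\ell$, nor $\SO_8^+(Q_1)$ with $Q_1$ of order $4$ modulo $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{hiss}, $\Phi'_\tau$ is a non-zero sum of cuspidal characters. So every factor of $C(s)$ has a cuspidal unipotent character, which settles the general linear case. Let $\lambda_1$ be that of $C_1$, let $T_1$ be a maximal torus with $\langle\lambda_1,R_{T_1}^{C_1}(1)\rangle\neq0$, and let $t\in T_1$ be an $\ell$-element. Choose such tori in the other factors too. By (F2) and \eqref{shift}, $\Phi_\tau$ has a constituent in $\cE(K,st)$, and this constituent is cuspidal. Hence the connected centraliser of $t$ in $C_1$ has a cuspidal unipotent character.

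(1) Let $m$ be the absolute rank of $C_1$, and take $d=1$ in (F3). The core of $\lambda_1$ has rank zero. This is clear for partitions. For the cuspidal symbol, moving the odd entries to the other row turns $1$-cohooks into $1$-hooks and gives a symbol of defect $0$ or $1$. So we may take $T_1=\U_1(Q_1)^m$ and $t=(z,1,\dots,1)$ with $z$ of order $\ell$. The centraliser of $t$ has a factor of the same kind as $C_1$, of rank $m-1$. By (F2) this forces $m\leqslant 1$, and $C_1$ is trivial, $\U_1$ or $\SO_2^-$.

(2) Take $d=3$ and $d=2$ respectively. The partition $(3,2,1)$ and the symbol $(0,1,2,3;\,-)$ have empty core. So we may take $T_1=\U_1(Q_1^d)^2$ and $t=(z,z)$ with $z$ of order $\ell$. The centraliser is $\U_2(Q_1^d)$, which has no cuspidal unipotent character.
\end{proof}

\begin{lemma}\label{torus}
Suppose that $C(s)$ is a torus $T$, and that $\ell=2$, or $(*)$ holds, or $K$ is general linear. Then every simple module in the series $s$ lifts uniquely, to a constituent of $\pm R_T^K(s)$.
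\end{lemma}

\begin{proof}
Suppose first that the full centraliser of $s$ is connected. This holds for groups with connected centre, and for $\ell=2$ since $s$ then has odd order. The blocks in the series $s$ consist of the irreducible characters $\pm R_T^K(st)$, which all have the same reduction. Every irreducible Brauer character is an integral combination of reductions, so this reduction is the only simple module. Under $(*)$, apply this to $\wt K$ and use Lemma \ref{clifford}.
\end{proof}

In particular, supercuspidal modules of general linear groups lift uniquely, as is well known.

\subsection{Thin cuspidal modules}
Call an $\ell'$-element $s$ \emph{cyclic} if $C(s)$ has cyclic Sylow $\ell$-subgroups, or if $K$ is unitary and each factor of $C(s)$ does.

\begin{lemma}\label{cyclic}
Assume $(*)$, and let $S$ be a cuspidal simple module of $K$ in a cyclic series $s$. Then $S$ is thin. If $S$ is supercuspidal, it lifts uniquely.
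\end{lemma}

\begin{proof}
By Lemma \ref{clifford} we may work in $\wt K$. Jordan decomposition commutes with Harish-Chandra restriction \cite{FS89}. It also identifies the $\Phi'_S$ with the corresponding characters for the unipotent blocks of $C(s)$: this is due to Fong--Srinivasan \cite{FS90} for blocks with cyclic defect, and to Bonnaf\'e--Rouquier \cite{BR} for unitary groups. As $S$ is cuspidal, $C(s)$ lies in no proper split Levi subgroup of $K^*$, so it has no general linear factor. We are reduced to a cuspidal module $S$ in a unipotent block of a classical group with cyclic defect group, which we may suppose non-trivial.

We recall the description of such a block from \cite{FS90}. Its unipotent characters are the constituents of a Lusztig induction $R_{L_0}(\lambda)$, where $L_0$ is the product of a cyclic torus and a classical group and $\lambda$ is the core of the block. Each is obtained from $\lambda$ by moving one entry of its $\beta$-set or symbol. The Brauer tree is a line, which the exceptional vertex cuts into at most two branches. Along a branch the characters are ordered by the entry moved, and their multiplicities $\pm1$ in $R_{L_0}(\lambda)$ alternate.

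Let $X$ be the set of vertices which the edge $S$ separates from the exceptional vertex. Then $\varphi_S$ is the alternating sum of the members of $X$. So its Lusztig restriction to $L_0$ is a non-zero multiple of the sum of the conjugates of $\lambda$. By (F4) and transitivity of Lusztig restriction, $L_0$ lies in no proper split Levi subgroup and $\lambda$ is cuspidal.

Hence the entries move from one row of a cuspidal symbol to the other, or from one runner of the $2$-abacus of a $2$-core to the other, and each direction gives one branch. Both rows are initial segments. A branch therefore lies in one Harish-Chandra series, where it is labelled in order by the bipartitions $(n-j;1^j)$, $0\leqslant j\leqslant n$, up to exchanging the components. These characters of the relative Weyl group have degrees $\binom nj$. If $X$ has $i+1\leqslant n$ elements, then the cuspidal character of the series occurs in a proper Harish-Chandra restriction of $\varphi_S$ with multiplicity
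\[
\pm\sum_{j=0}^i(-1)^j\binom nj=\pm\binom{n-1}{i}\neq0,
\]
which contradicts (F4). So $X$ is a whole branch, $S$ meets the exceptional vertex, and $S$ is thin. If $S$ is supercuspidal then $\Phi'_S$ is cuspidal, so $n=0$. Then $\Phi'_S$ is a leaf, and reduces to $S$.
\end{proof}

\begin{lemma}\label{generic}
Assume $(*)$. Every cuspidal simple module of $K$ in the series $s$ is thin in each of the following cases:
\begin{enumerate}
\item every simple component of $C(s)$ is of untwisted type $A$ over its field of definition;
\item $Q$ has order $4$ modulo $\ell$ and $C(s)=\SO_6^-(Q)\times\SO_4^-(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Again we work in $\wt K$. The Gelfand--Graev character is projective, and its part in the Lusztig series of $s$ is the irreducible character $\St_s$ which corresponds to the Steinberg character of $C(s)$. So it suffices to show that $\langle\varphi_S,\St_s\rangle\neq0$. In both cases $C(s)$ has type $A$, so $\varphi_S$ is uniform. By (F4) it is a combination of the $R_T(s)$ with $T$ elliptic in $C(s)$. In case (1) there is only one class of such tori, and $\langle R_T(s),\St_s\rangle=\pm1$.

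In case (2) the group $C(s)$ has type ${}^2A_3(Q)\times A_1(Q^2)$. There are two classes of elliptic tori, with cycle types $(1^4)$ and $(3,1)$ in the first component. Let $a$ and $b$ be their coefficients. By the character table of $S_4$, the characters whose first label is $(1^4)$, $(2^2)$ or $(3,1)$ occur in $\varphi_S$ with multiplicity $\pm(a+b)$, $\pm(2a-b)$ or $\pm3a$ respectively. If $a+b=0$ then both $(2^2)$ and $(3,1)$ occur. These have different $4$-cores, so the corresponding characters lie in different blocks \cite{FS89}. This is impossible.
\end{proof}

\section{Supercuspidal support for finite classical groups}

\subsection{Unicity}
Call an $\ell'$-element $s\in K^*$ \emph{toral} if, for every supercuspidal pair $(L,\tau)$ of $K$ in the series $s$, the connected centraliser in $L^*$ of the element attached to $\tau$ is a torus. If $K^*$ is orthogonal, let $\nu(s)\in\{0,1,2\}$ be the number of eigenspaces of $s$, for the eigenvalues $\pm1$, which are even-dimensional and non-split. Otherwise put $\nu(s)=0$.

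\begin{lemma}\label{criteria}
Suppose that the supercuspidal modules of all Levi subgroups of $K$ lift uniquely. Let $S$ be a simple module of $H$ above the series $s$. Its supercuspidal support is one $H$-conjugacy class in each of the following cases:
\begin{enumerate}
\item $S$ is thin;
\item $s$ is toral, and either $\ell=2$, or $\nu(s)=0$, or $H$ is special orthogonal and $\nu(s)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(L,\tau)$ be in the support and let $\wt\tau$ be a constituent of $\Phi'_\tau$. By Lemma \ref{clifford}, $\tau=r_\ell(\wt\tau)$.

(1) By Lemma \ref{hiss}, $(L,\wt\tau)$ is the cuspidal support of the irreducible character $\Phi'_S$, which is unique up to conjugacy.

(2) After conjugating, $\wt\tau$ lies above $\cE(L^\circ,s)$. The connected centraliser of $s$ in $L^*$ is both a torus and a split Levi subgroup of $C(s)$, so it is a maximally split torus $T$ of $C(s)$. As $\wt\tau$ is cuspidal, $L^*$ is the centraliser of the split part of $T$. Thus $L$ and $\chi=\pm R_T^{L^\circ}(s)$ are determined up to conjugacy, and $\wt\tau$ lies above a constituent of $\chi$.

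The norm $\langle\chi,\chi\rangle$ is the number of components of the centraliser of $s$ in $L^*$. The $\pm1$-eigenspaces of the classical part of $s$ are the anisotropic kernels of those of $s$. So the norm is $2^{\nu(s)}$ if $K$ is symplectic, $2^{\max(\nu(s)-1,0)}$ if $K$ is even special orthogonal, and $1$ otherwise. If $\ell=2$ then $-1$ is not an eigenvalue of $s$. Hence $\chi$ is irreducible in all our cases.

It remains to consider $L\neq L^\circ$. If $\ell=2$, there is only one simple module above $r_\ell(\chi)$. If $H$ is odd orthogonal, then $L=L^\circ\times\{\pm1\}$ and $S$ determines the action of $-1$. If $H$ is even orthogonal and $\nu(s)=0$, the classical part of $s$ has no eigenvalue $\pm1$, so $\chi$ is not $L$-stable and $\wt\tau=\Ind\chi$.
\end{proof}

We call a group $H$ \emph{good} if every supercuspidal module of $H^\circ$ lifts uniquely, and the supercuspidal support of every cuspidal simple module of $H$ lies in one $H^+$-conjugacy class.

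\begin{thm}\label{good}
Let $H$ be a finite classical group over $\mathbb F_Q$, acting on a space of Witt index $w$ over the field $k$. Then $H$ is good in each of the following cases, where in (i)--(iii) we suppose that $H=H^+$.
\begin{enumerate}[(i)]
\item $\ell=2$.
\item $\ell$ is odd, and either $H$ is unitary and $-Q$ has even order modulo $\ell$, or $H$ is not unitary and $Q$ has odd order modulo $\ell$.
\item $\ell\nmid|\GL_w(k)|$.
\item $H$ is unitary and $\ell\mid Q+1$; or $H=\U_6(Q)$ and $Q$ has order $6$ modulo $\ell$.
\item $\ell\mid Q+1$ and $H$ is $\Sp_4$, $\Or_4^+$, $\Or_5$, $\Or_6^+$, $\Or_7$, $\SO_6^-$ or $\SO_8^-$.
\item $Q$ has order $4$ modulo $\ell$ and $H$ is $\Or_8^+$, $\SO_{10}^+$ or $\SO_{10}^-$.
\end{enumerate}
\end{thm}

\begin{proof}
We begin with (ii). Let $\chi,\chi'$ be irreducible characters whose cuspidal supports have inequivalent classical parts. We claim that their scalar product over the $\ell$-regular elements vanishes, and argue by induction on the dimension.

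Let $x\neq1$ be an $\ell$-element. By hypothesis, the minimal polynomial of an eigenvalue $z\neq1$ of $x$ is not self-dual. So $C_H(x)=C_1\times H_0$ lies in a proper Levi subgroup $L=\GL_m(k)\times H_0$, where $H_0$ is the isometry group of the space fixed by $x$. Let $N$ be the corresponding unipotent radical and $y\in C_H(x)$ be $\ell$-regular. Then $xy$ centralises no non-trivial element of $N$, so all elements of $xyN$ are conjugate, and $\chi(xy)=r_L^H(\chi)(xy)$. The constituents of $r_L^H(\chi)$ have the same classical part as $\chi$, and likewise for $\chi'$. By induction $\sum_y\chi(xy)\overline{\chi'(xy)}=0$. Summing over the classes of $x$ and using $\langle\chi,\chi'\rangle=0$ proves the claim.

Blocks are the connected components of the relation that the $\ell$-regular scalar product is non-zero. So the classical part is constant on each block. In particular a cuspidal character is alone in its block and has defect zero, and supercuspidal modules lift uniquely. It also follows that all pairs in the support of a simple module $S$ have equivalent classical parts. A supercuspidal module of a general linear factor is determined by an irreducible polynomial, by Lemmas \ref{factors} and \ref{torus}. Once the classical part is fixed, these polynomials can be read, up to order and duality, from the characteristic polynomial of the element $s$ attached to $S$. This proves (ii).

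We may now assume that $\ell=2$ or $(*)$ holds. We show that every $s$ is toral, or is cyclic with $\ell$ odd.
\begin{itemize}
\item In (i) and in the first case of (iv), $s$ is toral by Lemma \ref{factors}(1). For (iv), note that the unitary factors of $C(s)$ are over fields $\mathbb F_{Q^f}$ with $f$ odd. The same lemma applies in (v): in absolute rank at most four, a factor which has a cuspidal unipotent character and is not a torus is defined over $\mathbb F_Q$ itself.
\item In (iii), let $2e$ be the order of $Q$. If $K$ contained a torus $\U_1(Q^e)^2$, then $w$ would be at least the order of $|k|$ modulo $\ell$. So $K$ and $K^*$ have cyclic Sylow $\ell$-subgroups.
\item In the second case of (iv), $s$ is cyclic unless $C(s)$ is $\U_6(Q)$ or $\U_2(Q^3)$. Then $s$ is toral by (F2) and Lemma \ref{factors}(2).
\item In (vi), by (F2) and Lemma \ref{factors}(2), a supercuspidal pair can only have $\U_3(Q)$ as a factor which is not a torus. If this happens, $C(s)$ is $\U_5(Q)$ or the product of $\U_3(Q)$ with a group of absolute rank at most two, and $s$ is cyclic.
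\end{itemize}
By Lemmas \ref{torus} and \ref{cyclic}, supercuspidal modules of $K$ lift uniquely. The classical factor of a Levi subgroup of $K$ is again the identity component of a group in our list, so Lemma \ref{criteria} applies.

Let $S$ be a cuspidal simple module of $H$ above the series $s$. If $s$ is cyclic and $\ell$ is odd, then $S$ is thin by Lemmas \ref{cyclic} and \ref{clifford}. Otherwise $s$ is toral, and Lemma \ref{criteria}(2) leaves only the following cases.
\begin{itemize}
\item $H=\Or_4^+$ or $\Or_6^+$. Here $K$ itself has untwisted type $A$.
\item $H=\Sp_4$ and $\nu(s)=1$; or $H=\SO_6^-$ or $\SO_8^-$ and $\nu(s)=2$. In the latter cases the two eigenspaces add up to a split space, which is therefore a proper subspace. So all simple components of $C(s)$ have type $A_1$.
\item $H=\Or_8^+$, $\nu(s)\geqslant1$, and $s$ is not cyclic. Then $C(s)$ contains a torus of order $(Q^2+1)^2$, so it is $\SO_4^-\times\SO_4^-$ or $\SO_4^-\times\U_1(Q^2)$.
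\item $H=\SO_{10}^\pm$, $\nu(s)=2$, and $s$ is not cyclic. A factor $\SO_8^-$ or $\U_3$ would make $s$ cyclic, as would $\SO_6^-\times\SO_2^-$. So either $C(s)=\SO_6^-\times\SO_4^-$, or all its simple components have untwisted type $A$.
\end{itemize}
In each case $S$ is thin by Lemmas \ref{generic} and \ref{clifford}, and we conclude by Lemma \ref{criteria}(1).
\end{proof}

\begin{lemma}\label{products}
A direct product of good groups is good. If $\Or_a$ and $\Or_b$ are good, so is $\mathrm S(\Or_a\times\Or_b)$. Every supercuspidal module of a good group lifts to an irreducible cuspidal $\ell$-adic representation.
\end{lemma}

\begin{proof}
The first statement is clear. Let $S$ be a cuspidal simple module of $H=\mathrm S(\Or_a\times\Or_b)$, and fix a simple module $S^+$ of $H^+$ above it. If $(L,\tau)$ is in the support of $S$, then $S^+$ is a subquotient of $i_{L^+}^{H^+}(\Ind_L^{L^+}\tau)$. So the support of $S^+$ contains a pair $(L^+,\tau^+)$ with $\tau^+$ above $\tau$, and this determines $(L,\tau)$ up to $H^+$-conjugacy. The last statement is Lemma \ref{clifford}(2), applied to each factor.
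\end{proof}

\subsection{Failure of unicity}

\begin{lemma}\label{positivity}
Let $\Xi$ be a virtual character of $H$ which agrees with a character on $\ell$-regular elements. Let $\Xi_X$ be its part in a Harish-Chandra series $X$, and suppose that $\langle\Gamma,\Xi_X\rangle<0$ for some projective character $\Gamma$. Then some simple module occurs both in the reduction of a constituent of $\Xi_X$ and in the reduction of a constituent of $\Xi-\Xi_X$.
\end{lemma}

\begin{proof}
Some $S$ has $\langle\Phi_S,\Xi_X\rangle<0$, whereas $\langle\Phi_S,\Xi\rangle\geqslant0$.
\end{proof}

\begin{thm}\label{badlarge}
Let $q$ have order $2d$ modulo $\ell$, and let $H$ be one of
\[
\Sp_{4d}(q),\ \SO_{4d+1}(q)\ \ (d\geqslant2);\quad \SO_{4d}^+(q)\ \ (d\geqslant3);\quad \U_{2d+1}(q)\ \ (d\geqslant3\text{ odd});\quad\U_{2d}(q)\ \ (d\geqslant5\text{ odd}).
\]
Then the supercuspidal support of some simple module of $H$ contains two pairs whose classical parts have different dimensions.
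\end{thm}

\begin{proof}
Let $H_0$ be $\Sp_4$, $\SO_5$, $\SO_8^+$, $\U_3$ or $\U_6$ respectively. Let $\mu$ be its cuspidal unipotent character, and $X$ the unipotent Harish-Chandra series of $H$ above $\mu$. We claim that $r_\ell(\mu)$ is irreducible and supercuspidal. The order of $H_0$ is prime to $\ell$ unless $d$ takes its least permitted value. In that case the Sylow $\ell$-subgroups are cyclic, and $\mu$ is a leaf joined to the exceptional vertex \cite{FS90}. The exceptional characters are Deligne--Lusztig characters of an elliptic torus, so they are cuspidal. The claim follows from Lemma \ref{hiss}. It therefore suffices to apply Lemma \ref{positivity} to some $\Xi$ whose constituents lie in $X$ or in the unipotent principal series.

Let $L_1=\U_1(q^d)\times H_1$, and let $T\subset L_1$ be a maximal torus containing $\U_1(q^d)^2$. We write $\beta$-sets and symbols with entries running down to $-\infty$. The core of the constituents of $R_T^H(1)$ is as follows, and we single out some of its entries.
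\begin{center}
\begin{tabular}{lll}
\toprule
$H$&Core&Chosen entries\\\midrule
$\Sp_{4d}$, $\SO_{4d+1}$&$(\dots,-1,0;\ \dots,-2,-1)$&$-d,\dots,0$ in the first row\\
$\SO^+_{4d}$&$(\dots,-2,-1;\ \dots,-2,-1)$&$-d,\dots,-1$ in the first row\\
$\U_{2d+1}$&$\{\dots,-3,-2,0\}$&$-d-1,-d+1,\dots,0$\\
$\U_{2d}$&$\{\dots,-2,-1\}$&$-d,-d+2,\dots,-1$\\\bottomrule
\end{tabular}
\end{center}
Each chosen entry $x$ can be moved to $x+d$, in the other row for a symbol, and this adds a hook. Moving $x$ gives a principal series character $\lambda_x$ of $H_1$. Moving $x\neq y$ gives a character $\chi_{x,y}\in X$. Adding any other hook to $\lambda_x$ restores the defect, or the $2$-core, of the core. So by (F3), $R_{L_1}^H(\lambda_x)$ is the sum of $\sum_{y\neq x}\pm\chi_{x,y}$ and a combination of principal series characters.

The group $L_1^*$ is the centraliser of an element of order $\ell$. If $\theta$ is the corresponding character of $L_1$, then $\epsilon R_{L_1}^H(\theta\lambda_x)$ is irreducible, for a sign $\epsilon$ independent of $x$. It agrees with $\Xi_x=\epsilon R_{L_1}^H(\lambda_x)$ on $\ell$-regular elements.

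Let $u<v$ be the two smallest chosen entries and put $\chi=\chi_{u,v}$. Removing a hook from $\chi$ gives $\lambda_u$ or $\lambda_v$. These are adjacent in the Brauer tree of the principal block of $H_1$, so they occur in $R_T^{L_1}(1)$ with opposite signs. Hence
\[
\langle\chi,R_T^H(1)\rangle=\pm\bigl(\langle\chi,\Xi_u\rangle-\langle\chi,\Xi_v\rangle\bigr).
\]
The left side is non-zero by (F3), and both terms on the right are $\pm1$. So we can choose $\Xi\in\{\Xi_u,\Xi_v\}$ with $\langle\chi,\Xi\rangle=-1$.

Let $A(\psi)$ be the degree in $q$ of the generic degree of a unipotent character $\psi$. Then $A(\chi_{x,y})$ strictly decreases when $y$ is replaced by the next chosen entry, provided this is not $x$. For a partition $(m_i)$ of $n$ we have $A=\binom n2-\sum\binom{m_i}2$, and the partition goes up in the dominance order. For a symbol with entries $b_i$, truncated and shifted to be non-negative, we have $A=\sum_{i<j}\max(b_i,b_j)-\sum b_i(b_i+1)$ up to a constant. The entries $y+1,y+d$ are replaced by $y,y+d+1$. This raises the second sum by $2d$, and the first by at most $2d-1$ since no entry occurs more than twice. Thus $A(\chi)>A(\psi)$ for every other constituent $\psi$ of $\Xi_X$.

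By Lusztig \cite{Lus} and Taylor \cite{Tay}, each $\psi$ has a wave front set, a unipotent class of dimension $2A(\psi)$. The character $\psi$ occurs in a generalised Gelfand--Graev character attached to this class, and in none attached to a class of greater dimension. These characters are induced from $p$-subgroups, so they are projective. Take one, $\Gamma$, which is attached to the wave front set of $\chi$ and contains $\chi$. Then $\langle\Gamma,\Xi_X\rangle=-\langle\Gamma,\chi\rangle<0$.
\end{proof}

\begin{remark}
For $\U_7(q)$ and $d=3$ we have $\Xi=\chi_{(1^7)}-\chi_{(2^3,1)}-\chi_{(3,2,1^2)}+\chi_{(4,1^3)}$ and $\Xi_X=\chi_{(4,1^3)}-\chi_{(2^3,1)}$.
\end{remark}

\begin{thm}\label{badsmall}
Let $\ell$ be an odd prime dividing $q+1$, and let $H$ be $\Sp_6(q)$, $\Or_6^-(q)$ or $\SO_8^+(q)$. Let $H_0$ be $\Sp_2(q)$, $\Or_2^-(q)$ or $\SO_4^+(q)$ respectively. Then the supercuspidal support of some simple module of $H$ contains two pairs with Levi subgroup $\GL_1(q)^2\times H_0$ whose classical parts are non-isomorphic and $H_0^+$-stable.
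\end{thm}

\begin{proof}
Let $s\in K^*$ satisfy $s^2=1$ and have a non-split eigenspace of dimension six, with eigenvalue $-1$ if $H=\Sp_6$ and $1$ otherwise. We write $\zeta$ for the character, of order at most two, which $s$ defines on a linear or unitary factor of a Levi subgroup. If $H=\Or_6^-$, put $H^\sharp=\SO_6^-$ and let $\alpha$ be twisting by the determinant. Otherwise put $H^\sharp=\wt K$ and let $\alpha$ be conjugation by a similitude with non-square multiplier.

We define cuspidal characters $\tau^\pm$ of $H_0$, exchanged by $\alpha$. For $\Or_2^-$ they are $1$ and $\det$. For $\Sp_2$ they are the characters $\omega^\pm$ of degree $(q-1)/2$. For $\SO_4^+$ they are the two constituents of the Deligne--Lusztig character of $\SO_2^-\times\SO_2^-$ attached to $(1,-1)$. On $\SL_2\times\SL_2$ these become $\omega^+\otimes\omega^++\omega^-\otimes\omega^-$ and $\omega^+\otimes\omega^-+\omega^-\otimes\omega^+$, so each is stable under $\Or_4^+$. The semisimple element attached to $\tau^\pm$ has an elliptic torus as its connected centraliser. By Lemmas \ref{hiss}, \ref{clifford} and \ref{torus}, the reductions of $\tau^\pm$ are irreducible, supercuspidal and distinct. Let $X^\pm$ be the Harish-Chandra series of $\zeta\otimes\tau^\pm$. These two series are distinct, and we must find a simple module occurring in the reductions of both.

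The group $C(s)$ has type ${}^2A_3$. So the corresponding Lusztig series of $H^\sharp$ consists of five characters, indexed by the partitions $\lambda$ of $4$, which form one Harish-Chandra series. Each gives by restriction or induction a character $\chi_\lambda^++\chi_\lambda^-$ of $H$, with $\chi_\lambda^\pm\in X^\pm$ exchanged by $\alpha$.

Let $L_1=\U_2(q)\times H_0$. For a linear character $\theta$ of $\U_2(q)$ of order $1$ or $\ell$, put
\[
\Xi_\theta^\pm=\epsilon R_{L_1}^H(\theta\zeta\St\otimes\tau^\pm),
\]
with the sign $\epsilon$ which makes the degree positive. For $\Or_6^-$ this is the Lusztig induction of Digne--Michel \cite{DM}. The restriction of $\Xi_\theta^+$ to $\ell$-regular elements does not depend on $\theta$, and $\alpha$ exchanges $\Xi^+_\theta$ and $\Xi^-_\theta$. The sum $\Xi_\theta^++\Xi_\theta^-$ can be computed in $H^\sharp$. For $\theta\neq1$ it comes from an irreducible character, so it has norm at most $2$; here the norm of $f$ is $\langle f,f\rangle$. For $\theta=1$, Pieri's rule and the signs of Ennola duality give
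\begin{equation}\label{sum}
\Xi_1^++\Xi_1^-=\sum_\pm\bigl(\chi^\pm_{(1^4)}-2\chi^\pm_{(2,1^2)}+\chi^\pm_{(2^2)}-\chi^\pm_{(3,1)}\bigr),
\end{equation}
which has norm $14$.

We now bound the difference. Put $\gamma=\tau^+-\tau^-$, and let $T_1=\GL_1(q^2)$ and $T_2=\U_1(q)^2$ be the maximal tori of $\U_2(q)$. By transitivity,
\[
\Xi_\theta^+-\Xi_\theta^-=\tfrac\epsilon2\bigl(R_{T_1\times H_0}^H(\theta\zeta\otimes\gamma)-R_{T_2\times H_0}^H(\theta\zeta\otimes\gamma)\bigr).
\]
The two terms in brackets are orthogonal, and the $i$-th has norm at most $2w_i$, where $w_i$ is the order of the stabiliser of $\theta|_{T_i}$ in the relative Weyl group of $T_i\times H_0$. For $\Or_6^-$ this is the scalar product formula for Deligne--Lusztig characters on the non-identity component \cite[\S4]{DM}. In the other two cases it follows from the Mackey formula \cite{BoMi}. Indeed all proper Lusztig restrictions of $\gamma$ vanish, because $\gamma$ is orthogonal to uniform functions, while every class function on a proper Levi subgroup of $H_0$ is uniform.

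We have $(w_1,w_2)=(4,8)$ for $\theta=1$ and $(2,2)$ for $\theta\neq1$. So the difference has norm at most $6$ and $2$ respectively. It is orthogonal to the sum, as $\alpha$ acts on them by opposite signs. Thus for $\theta\neq1$ the norm of $\Xi^+_\theta$ is at most $1$, and $\Xi^+_\theta$ is an irreducible character. The norm of $\Xi=\Xi_1^+$ is at most $(14+6)/4=5$.

By \eqref{sum}, the coefficients of $\chi_\lambda^+$ and $\chi_\lambda^-$ in $\Xi$ add up to $1,-2,1,-1$ for the four partitions shown. The bound $5$ forces both coefficients for $(2,1^2)$ to be $-1$, one coefficient to be zero for each of the other three partitions, and both to be zero for $(4)$. Let $X\in\{X^+,X^-\}$ be the series in which $(1^4)$ has coefficient zero. Then
\[
\Xi_X(1)\leqslant\chi^+_{(2^2)}(1)-\chi^+_{(2,1^2)}(1)<0,
\]
since these two degrees are in the ratio $q^2(q^2+1):q^3(q^2-q+1)$. Apply Lemma \ref{positivity} with $\Gamma$ the regular character.
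\end{proof}

\section{Cuspidal representations of $p$-adic classical groups}\label{types}

\subsection{$\kappa$-induction and restriction}
We recall what we need from \cite{St08,MiSt,KS}. Let $[\Lambda,n,0,\beta]$ be a skew semisimple stratum, with $E=F[\beta]=\bigoplus E_i$ and $V=\bigoplus V_i$. Suppose that the centraliser $G_E$ of $\beta$ has compact centre and that $\Lambda$ defines a maximal parahoric subgroup of $G_E$. We have compact open subgroups $J^1\subset J\subset G$ and $J^+\subset G^+$. A skew semisimple character determines a Heisenberg representation $\eta$ of $J^1$.

Put $H=J/J^1$ and $H^+=J^+/J^1$. Each $V_i$ has two residual spaces over $k_{E_i}$. Their dimensions add up to $\dim_{E_i}V_i$, and their Witt indices add up to that of $V_i$ over $E_i$. Let $E_{i,0}\subset E_i$ be the field fixed by the involution. Both residual spaces are hermitian if $E_i/E_{i,0}$ is unramified quadratic. One is symplectic and one orthogonal if $E_i/E_{i,0}$ is ramified. Both have the type of $V$ if $E_i=F_0$. None is a split orthogonal plane. The group $H^+$ is the product of their isometry groups. We have $H=H^+$ unless $G$ is special orthogonal and $\ker\beta\neq0$, when the factor $\Or_a\times\Or_b$ coming from $\ker\beta$ is replaced by $\mathrm S(\Or_a\times\Or_b)$. A residual space of $V_i$ of Witt index $w$ satisfies
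\begin{equation}\label{witt}
w\,[k_{E_i}:k_F]\leqslant r .
\end{equation}

Fix an $\ell$-adic $\beta$-extension $\wt\kappa$ of $\eta$ to $J$ which extends to $J^+$ \cite[\S4.1]{St08}, and put $\kappa=r_\ell(\wt\kappa)$. Any other $\beta$-extension is a twist of this one by a character of $H$ trivial on unipotent elements. We call $(J,\kappa)$ a \emph{datum} for $G$ with finite quotient $H$. As in \cite{Kur}, we have adjoint exact functors
\[
\I_\kappa(\rho)=\ind_J^G(\kappa\otimes\rho),\qquad\R_\kappa(\pi)=\Hom_{J^1}(\kappa,\pi),
\]
and likewise for $\wt\kappa$. They commute with reduction modulo $\ell$.

\begin{thm}[Kurinczuk--Stevens, Henniart--Vign\'eras]\label{cusp}
If $\rho$ is a cuspidal simple module of $H$, then $\I_\kappa(\rho)$ is irreducible and cuspidal. Every irreducible cuspidal $\ell$-modular representation of $G$ arises in this way from some datum. For a fixed datum, $\I_\kappa(\rho)$ determines $\rho$. Finally, $\I_\kappa(\rho)$ is supercuspidal if and only if $\rho$ is.
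\end{thm}

The first two statements are \cite[Theorem A]{KS}. The third follows from \cite[Theorem B]{KS}, since an element which normalises $J$ and intertwines $\eta$ lies in $J$. The last is \cite[Theorem 1.3]{HV}, which also gives its analogue for the maximal simple types of $\GL_n(F)$.

\subsection{Covers}
Let $L$ be a Levi subgroup of $H$ which has cuspidal representations, and let $L_0$ be its classical factor. Choose a lift of the decomposition defining $L$ to a self-dual decomposition of $V$ subordinate to the stratum. This gives a Levi subgroup $M=\prod\GL_{n_j}(F)\times G(V_0)$, a compact open subgroup $J_M$ with finite quotient $L$, and a representation $\kappa_M=\bigotimes\kappa_j\otimes\kappa_0$ of $J_M$. The $\kappa_j$ are maximal $\beta$-extensions for the general linear groups, and $\kappa_0$ belongs to a datum for $G(V_0)$ with finite quotient $L_0$. Since $\wt\kappa$ is $J^+$-stable, conjugation by $J^+$ transports these choices.

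\begin{thm}[Stevens, Miyauchi--Stevens, Kurinczuk--Stevens, Blondel]\label{cover}
Let the coefficient field be $\Ql$, or $\Fl$ with $\ell$ odd. For every irreducible cuspidal representation $\tau$ of $L$, and a suitable parabolic subgroup $P$ with Levi factor $M$,
\[
\I_\kappa\bigl(i_L^H(\tau)\bigr)\simeq i_P^G\bigl(\ind_{J_M}^M(\kappa_M\otimes\tau)\bigr).
\]
\end{thm}

Indeed, by compatibility of $\beta$-extensions the left side is compactly induced from the pair $(J_P,\kappa_P\otimes\tau)$ of \cite[\S\S4--6]{St08}. This pair is a cover of $(J_M,\kappa_M\otimes\tau)$ by \cite[Theorem 4.3]{MiSt} and its modular version in \cite{KS}, and Blondel \cite[Theorem 2]{Blo} gives the isomorphism. These covers are first constructed over $L^\circ$. As Blondel's map is natural in $\tau$, and $\tau$ is a direct summand of a representation induced from an irreducible cuspidal representation of $L^\circ$, the statement for $L$ follows.

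If $\tau$ has classical part $\tau_0$, we call $(V_0,\I_{\kappa_0}(\tau_0))$ the classical part \emph{attached to} $(L,\tau)$.

\section{Subquotients of parabolically induced representations}

\subsection{Comparison with the finite quotient}
Fix a datum $(J,\kappa)$ with finite quotient $H$.

\begin{lemma}\label{up}
Let $\ell$ be odd, let $\rho$ be a simple module of $H$, and let $\pi$ be an irreducible quotient of $\I_\kappa(\rho)$. For each $(L,\tau)$ in the supercuspidal support of $\rho$, the supercuspidal support of $\pi$ contains a pair with the classical part attached to $(L,\tau)$.
\end{lemma}

\begin{proof}
By exactness and Theorem \ref{cover}, $\pi$ is a subquotient of $i_P^G(\Sigma)$ with $\Sigma=\ind_{J_M}^M(\kappa_M\otimes\tau)$. By Dat \cite{Dat18}, using second adjointness \cite{Dat09}, it is then a subquotient of $i_P^G(\sigma)$ for some irreducible subquotient $\sigma$ of $\Sigma$. The classical part of $\sigma$ is $\I_{\kappa_0}(\tau_0)$, which is supercuspidal by Theorem \ref{cusp}. Replace each general linear factor of $\sigma$ by a pair in its supercuspidal support.
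\end{proof}

\begin{lemma}\label{down}
Let $\rho$ be a cuspidal simple module of $H$, and let $(M',\sigma)$ be in the supercuspidal support of $\I_\kappa(\rho)$. Suppose that $\sigma$ lifts to an integral cuspidal $\ell$-adic representation $\wt\sigma$. Then there is a pair $(L,\tau)$ in the supercuspidal support of $\rho$ whose attached classical part is equivalent to that of $(M',\sigma)$, whatever the choices made in defining it.
\end{lemma}

\begin{proof}
Put $\Pi=i_{P'}^G(\wt\sigma)$, so that $\I_\kappa(\rho)$ occurs in $r_\ell(\Pi)$. By exactness, $\rho$ occurs in the reduction of an irreducible summand $\wt\rho$ of $\R_{\wt\kappa}(\Pi)$. Let $(L,\wt\tau)$ be the cuspidal support of $\wt\rho$. By adjunction and Theorem \ref{cover},
\[
\Hom_G\bigl(i_P^G(\ind_{J_M}^M(\wt\kappa_M\otimes\wt\tau)),\Pi\bigr)\simeq\Hom_H\bigl(i_L^H(\wt\tau),\R_{\wt\kappa}(\Pi)\bigr)\neq0 .
\]
By the Bernstein decomposition we may conjugate so that $M'=M$ and $\wt\sigma$ contains the type $\wt\kappa_M\otimes\wt\tau$. In particular the classical part of $\wt\sigma$ is $\I_{\wt\kappa_0}(\wt\tau_0)$.

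Its reduction is irreducible and supercuspidal. So $r_\ell(\wt\tau_0)$ is irreducible, and it is supercuspidal by Theorem \ref{cusp}. Cuspidal characters of finite general linear groups always have irreducible reduction \cite[III.2]{Vig96}. Those in $\wt\tau$ have supercuspidal reduction, by the analogue of Theorem \ref{cusp} for $\GL_n(F)$. Thus $\tau=r_\ell(\wt\tau)$ is irreducible and supercuspidal. Finally $\rho$ occurs in $r_\ell(\wt\rho)$, hence in $i_L^H(\tau)$.
\end{proof}

\subsection{The general linear factors}

\begin{thm}\label{FSthm}
Let $(M,\sigma)$ and $(M',\sigma')$ be in the supercuspidal support of an irreducible $\ell$-modular representation $\pi$ of $G$. If their classical parts are equivalent, then they are $G^+$-conjugate.
\end{thm}

\begin{proof}
Fargues--Scholze \cite[Theorem I.9.6]{FaSc} attach a semisimple parameter $\phi_\pi$ to each irreducible $\Fl$-representation. The construction is compatible with products and with restriction of scalars. The parameter of an irreducible subquotient of $i_P^G(\sigma)$ is the image of $\phi_\sigma$.

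For $\GL_n$ the construction gives the usual correspondence on cuspidal $\ell$-adic representations. It commutes with reduction modulo $\ell$, because excursion operators are defined integrally. So on supercuspidal $\ell$-modular representations it is the correspondence of Vign\'eras \cite{Vig01}, which is a bijection onto the irreducible $n$-dimensional $\Fl$-representations of the Weil group $W_F$.

Restrict $\phi_\pi$ to $W_F$ and compose with the standard representation $\mathrm{std}$. The semisimplification of the result is
\[
\bigoplus_{j=1}^k\bigl(\phi_{\sigma_j}\oplus\phi_{\sigma_j^*}\bigr)\oplus(\mathrm{std}\circ\phi_{\sigma_0}|_{W_F})^{\mathrm{ss}},
\]
where $\sigma_j^*$ is the $\operatorname{Gal}(F/F_0)$-conjugate of the contragredient of $\sigma_j$. The same formula holds for $\sigma'$. By Witt's theorem we may suppose that the two classical parts are equal, and cancel the last term. Hence the multisets of unordered pairs $\{\sigma_j,\sigma_j^*\}$ agree for $\sigma$ and $\sigma'$. An isometry of $V_0^\perp$ then carries $(M,\sigma)$ to $(M',\sigma')$.
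\end{proof}

\section{Supercuspidal support}

\begin{lemma}\label{reduction}
Suppose that the finite quotient of every datum is good, for $G$ and for the classical factors of all its Levi subgroups. Then $G$ has unicity.
\end{lemma}

\begin{proof}
Every supercuspidal representation of a Levi subgroup of $G$ has a cuspidal lift. For the classical factor this follows from Theorem \ref{cusp} and Lemma \ref{products}. For the general linear factors it is due to Vign\'eras \cite[III.5]{Vig96}.

Let $\pi$ be irreducible, fix a pair $(M_1,\pi_1)$ in its cuspidal support, and let $(V_1,\pi_0)$ be the classical part of this pair. Let $(M,\sigma)$ be in the supercuspidal support of $\pi$. By exactness of the Jacquet functor and the geometric lemma, $\pi_1$ is a subquotient of a representation of $M_1$ induced from a conjugate of $(M,\sigma)$. So the classical part of $(M,\sigma)$ is equivalent to that of a pair in the supercuspidal support of $\pi_0$.

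Write $\pi_0=\I_\kappa(\rho)$. The support of $\rho$ lies in one $H^+$-conjugacy class, and we may make the choices of Section \ref{types} for its members by conjugating one choice under $J^+$. By Lemma \ref{down}, all pairs in the support of $\pi_0$ have equivalent classical parts. The same then holds for $\pi$, and we conclude by Theorem \ref{FSthm}.
\end{proof}

\begin{thm}\label{main}
Unicity fails for $G$ if and only if $q$ has even order $2d$ modulo $\ell$, the pair $(G,\ell)$ is not in (E1)--(E3), and one of the following holds:
\begin{enumerate}
\item $G$ is an unramified unitary group, $d$ is odd, and $3\leqslant d\leqslant r$;
\item $G$ is not an unramified unitary group, and $2d\leqslant r$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Unicity.} Suppose that the stated condition does not hold. Then it does not hold for the classical factor of any Levi subgroup either. By Lemmas \ref{reduction} and \ref{products}, it suffices to check that the factors of each finite quotient $H$ of $G$ appear in Theorem \ref{good}.

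If $q$ has odd order modulo $\ell$, they fall under (i) or (ii). Suppose that $q$ has order $2d$. The order of $|k_F|$ is $d$ if $G$ is an unramified unitary group, and $2d$ otherwise. If $r$ is less than this order, all factors fall under (iii), by \eqref{witt}.

Let $G$ be an unramified unitary group. Then $E_i=E_{i,0}F$, so the factors are groups $\U_m(q^f)$ with $f$ odd and $mf\leqslant\dim V$. They fall under (ii) if $d$ is even and under (iv) if $d=1$. In case (E3) they fall under (iii), except for $\U_6(q)$ and $\U_2(q^3)$, which fall under (iv).

In case (E1), factors over a field $\mathbb F_Q$ with $Q\equiv1\bmod\ell$ fall under (ii), and the other unitary factors under (iv). The remaining factors of dimension at most five fall under (iii) or (v). Larger ones occur only in the factor $\mathrm S(\Or_a\times\Or_b)$ of a special orthogonal group. Here $\dim\ker\beta\leqslant6$, or $\ker\beta=V$ is split of dimension $7$, or $\ker\beta=V$ has dimension $8$ and Witt index $3$. No residual space is a split plane. So either both $\Or_a$ and $\Or_b$ fall under (iii) or (v), or the factor is $\SO_6^-$ or $\SO_8^-$, which fall under (v).

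In case (E2), unitary factors fall under (ii) or (iv), as $-q^f$ has order $1$, $2$ or $4$. A residual space of a $V_i$ with $E_i/E_{i,0}$ ramified has $w[k_{E_i}:k_F]\leqslant\frac14\dim V<4$, so it falls under (iii). For the factor $\mathrm S(\Or_a\times\Or_b)$, either $a+b\leqslant8$, or $a+b=10$ with $a$ and $b$ even. So either both $\Or_a$ and $\Or_b$ fall under (iii) or (vi), or the factor is $\SO_{10}^\pm$, which falls under (vi).

\medskip
\emph{Failure of unicity.} We find an irreducible $\pi$ whose support contains two inequivalent classical parts. If $\pi$ has this property for $G(V)$, so does any irreducible subquotient of the representation induced from $1\otimes\pi$ after adding a hyperbolic plane to $V$. So it suffices to treat the smallest space satisfying the condition in each Witt class.

Write $V=V'\perp V''$, where $V''$ is zero, or a line in the unitary case, or an anisotropic plane in the orthogonal case. Take $\beta=0\oplus\beta''$, with $\beta''$ skew, minimal and of negative valuation if $V''\neq0$. Then $G_E$ is the product of $G(V')$ and a compact torus. Choose $\Lambda$ so that one residual space of $V'$ has the full Witt index of $V'$. All other residual spaces are then anisotropic. With the choices in the following table, $H$ maps onto the group $\overline H$ shown. An even-dimensional quadratic space is called ramified or unramified according to its discriminant.

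\begin{center}
\small
\begin{tabular}{llll}
\toprule
$d$&$V$&$V'$&$\overline H$\\\midrule
odd, $\geqslant5$&unramified hermitian, split, dimension $2d$&$V$&$\U_{2d}$\\
odd, $\geqslant3$&unramified hermitian, dimension $2d+1$ or $2d+2$&dimension $2d+1$&$\U_{2d+1}$\\
$\geqslant2$&symplectic or ramified hermitian, $r=2d$&$V$&$\Sp_{4d}$\\
$\geqslant2$&quadratic, odd-dimensional or ramified, $r=2d$&$V$&$\SO_{4d+1}$\\
$\geqslant2$&quadratic, unramified, dimension $4d+4$&ramified, dimension $4d+2$&$\SO_{4d+1}$\\
$\geqslant3$&quadratic, unramified, quasi-split, $r=2d$&split, dimension $4d$&$\SO^+_{4d}$\\\midrule
$1$&symplectic or ramified hermitian, quasi-split, $r=3$&$V$&$\Sp_6$\\
$1$&quadratic or ramified hermitian, not quasi-split, $r=2$&$V$&$\Or_6^-$\\
$1$&quadratic, $r=4$, dimension $8$ or $10$&split, dimension $8$&$\SO_8^+$\\
$1$&quadratic, $r=4$, dimension $9$&non-split, dimension $7$&$\Or_6^-$\\\bottomrule
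\end{tabular}
\end{center}

In the fifth row $V''$ is any ramified plane. In the last row $V''$ is an anisotropic plane which does not represent the anisotropic kernel of $V$. The table contains the smallest space in each Witt class for which we claim failure.

Let $\rho$ be the inflation to $H$ of the simple module of $\overline H$ given by Theorem \ref{badlarge} or \ref{badsmall}. As $H^\circ$ is the product of $\overline H^{\,\circ}$ and an anisotropic torus, the two pairs found there inflate to pairs in the supercuspidal support of $\rho$. Let $\pi$ be an irreducible quotient of the finitely generated representation $\I_\kappa(\rho)$. By Lemma \ref{up}, both attached classical parts occur in the support of $\pi$.

For $d\geqslant2$ they live on spaces of different dimensions, so they are inequivalent. For $d=1$ they are $\I_{\kappa_0}(\tau^+)$ and $\I_{\kappa_0}(\tau^-)$ for one datum of one group $G(V_0)$, where $\tau^\pm$ now denote the inflated reductions. These are non-isomorphic by Theorem \ref{cusp}. If $V_0$ is not an even-dimensional quadratic space, its isometries act on $G(V_0)$ by inner automorphisms. Otherwise, the group $J^+$ of this datum contains an element of determinant $-1$, and it fixes $\kappa_0$ and, by Theorem \ref{badsmall}, both $\tau^\pm$. In either case each $\I_{\kappa_0}(\tau^\pm)$ is stable under all isometries of $V_0$. So the two classical parts are inequivalent, and unicity fails.
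\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Blo} C. Blondel, Quelques propri\'et\'es des paires couvrantes, \emph{Math. Ann.} 331 (2005).
\bibitem{BoMi} C. Bonnaf\'e and J. Michel, Computational proof of the Mackey formula for $q>2$, \emph{J. Algebra} 327 (2011).
\bibitem{BR} C. Bonnaf\'e and R. Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, \emph{Publ. Math. IH\'ES} 97 (2003).
\bibitem{BMM} M. Brou\'e, G. Malle and J. Michel, Generic blocks of finite reductive groups, \emph{Ast\'erisque} 212 (1993).
\bibitem{BrMi} M. Brou\'e and J. Michel, Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini, \emph{J. reine angew. Math.} 395 (1989).
\bibitem{Cui} P. Cui, Supercuspidal support of irreducible modulo $\ell$-representations of $\SL_n(F)$, arXiv:2109.10248.
\bibitem{Dat09} J.-F. Dat, Finitude pour les repr\'esentations lisses de groupes $p$-adiques, \emph{J. Inst. Math. Jussieu} 8 (2009).
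\bibitem{Dat18} J.-F. Dat, Simple subquotients of big parabolically induced representations of $p$-adic groups, \emph{J. Algebra} 510 (2018).
\bibitem{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, Local Langlands in families: the banal case, arXiv:2406.09283.
\bibitem{DM} F. Digne and J. Michel, Groupes r\'eductifs non connexes, \emph{Ann. Sci. \'Ecole Norm. Sup.} 27 (1994).
\bibitem{Dud} O. Dudas, Non-uniqueness of supercuspidal support for finite reductive groups, \emph{J. Algebra} 510 (2018).
\bibitem{DuMa} O. Dudas and G. Malle, Decomposition matrices for low-rank unitary groups, \emph{Proc. London Math. Soc.} 110 (2015).
\bibitem{FaSc} L. Fargues and P. Scholze, Geometrization of the local Langlands correspondence, arXiv:2102.13459.
\bibitem{FS89} P. Fong and B. Srinivasan, The blocks of finite classical groups, \emph{J. reine angew. Math.} 396 (1989).
\bibitem{FS90} P. Fong and B. Srinivasan, Brauer trees in classical groups, \emph{J. Algebra} 131 (1990).
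\bibitem{Geck} M. Geck, Basic sets of Brauer characters of finite groups of Lie type II, \emph{J. London Math. Soc.} 47 (1993).
\bibitem{GH} M. Geck and G. Hiss, Basic sets of Brauer characters of finite groups of Lie type, \emph{J. reine angew. Math.} 418 (1991).
\bibitem{GM} M. Geck and G. Malle, \emph{The character theory of finite groups of Lie type}, Cambridge University Press, 2020.
\bibitem{HKSS} D. Helm, R. Kurinczuk, D. Skodlerack and S. Stevens, Block decompositions for $p$-adic classical groups and their inner forms, arXiv:2405.13713.
\bibitem{HV} G. Henniart and M.-F. Vign\'eras, Representations of a reductive $p$-adic group in characteristic distinct from $p$, \emph{Tunis. J. Math.} 4 (2022); numbering as in arXiv:2010.06462.
\bibitem{Hiss} G. Hiss, Supercuspidal representations of finite reductive groups, \emph{J. Algebra} 184 (1996).
\bibitem{Kur} R. Kurinczuk, $\ell$-modular representations of unramified $p$-adic $\U(2,1)$, \emph{Algebra Number Theory} 8 (2014).
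\bibitem{KS} R. Kurinczuk and S. Stevens, Cuspidal $\ell$-modular representations of $p$-adic classical groups, \emph{J. reine angew. Math.} 764 (2020).
\bibitem{Lus} G. Lusztig, A unipotent support for irreducible representations, \emph{Adv. Math.} 94 (1992).
\bibitem{MiSe} A. M\'inguez and V. S\'echerre, Repr\'esentations lisses modulo $\ell$ de $\GL_m(D)$, \emph{Duke Math. J.} 163 (2014).
\bibitem{MiSt} M. Miyauchi and S. Stevens, Semisimple types for $p$-adic classical groups, \emph{Math. Ann.} 358 (2014); numbering as in arXiv:1212.0525.
\bibitem{St08} S. Stevens, The supercuspidal representations of $p$-adic classical groups, \emph{Invent. Math.} 172 (2008).
\bibitem{Tay} J. Taylor, Generalized Gelfand--Graev representations in small characteristics, \emph{Nagoya Math. J.} 224 (2016).
\bibitem{Vig96} M.-F. Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Birkh\"auser, 1996.
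\bibitem{Vig98} M.-F. Vign\'eras, Induced $R$-representations of $p$-adic reductive groups, \emph{Selecta Math.} 4 (1998).
\bibitem{Vig01} M.-F. Vign\'eras, Correspondance de Langlands semi-simple pour $\GL(n,F)$ modulo $\ell\neq p$, \emph{Invent. Math.} 144 (2001).
\end{thebibliography}

\end{document}
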